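\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\def\e{\epsilon}
\def\p{\partial}
\def\cP{{\mathcal P}}
\def\cD{{\mathcal D}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\PP{{\mathbb P}^1}

\begin{document}

\title[Curved pencils and their dispersive deformations]
{Curved pencils of metrics, non-local bi-Hamiltonian structures and their dispersive deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The dispersive deformations of a semisimple flat pencil of metrics in dimension $n$ are classified by $n$
functions of one variable, the central invariants. We prove that flatness is not needed. Every semisimple
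pencil of non-local Ferapontov brackets, with any finite number of commuting non-local terms, has a deformation
to all orders with arbitrarily prescribed central invariants, and this deformation is locally unique up to
Miura transformations. The whole hydrodynamic hierarchy of the pencil deforms with it.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A flat pencil of metrics defines a pair of compatible Poisson brackets of hydrodynamic type \cite{dn,D}.
Dubrovin and Zhang \cite{dz} proposed to classify integrable hierarchies through the dispersive deformations of
such pairs. For semisimple flat pencils this has been achieved. Liu and Zhang \cite{lz1} and Dubrovin, Liu and
Zhang \cite{dlz} showed that a deformation is determined, up to Miura transformations, by $n$ functions of one
variable, its central invariants (see also \cite{cks}). Carlet, Posthuma and Shadrin \cite{cps} showed that
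these functions are arbitrary.

David and Strachan \cite{ds1,ds2} found that a large part of the geometry of flat pencils persists for
compatible pencils with curvature, and they produced examples by modifying the Saito construction. Curved pencils
lead to the non-local brackets of Ferapontov \cite{fer}, and the study of the resulting hierarchies is left open in
\cite{ds2}. The question answered here is whether the deformation theory also survives the loss of flatness.

As far as we know, this has been established only for pencils which become flat after a reciprocal change of the variable $x$.
Liu and Zhang \cite{lz2} developed the calculus of such transformations, and Lorenzoni, Shadrin and Vitolo \cite{lsv}
reduced the deformation problem for these pencils to the flat one. Their metrics are all conformally flat. The lack of
a general theory of non-local Hamiltonian structures is pointed out in \cite{lwz}. Two difficulties appear in general.
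The non-local part of a bracket is built from flows, which must be deformed together with the bracket. Moreover,
Getzler's theorem \cite{getzler}, which allows one to remove the dispersion from one of two local brackets, fails.
For instance, the fourth Hamiltonian operator of KdV contains the KdV flow in its non-local part \cite{mn}, and no Miura
transformation makes this flow dispersionless.

Our main result, Theorem \ref{main}, is that the answer is nevertheless the same as in the flat case. It is stated in
Section \ref{statement}. In Section \ref{complex} we construct a complex which governs the brackets and the flows
simultaneously. It consists of the sections of a complex of sheaves on $U\times\PP$, where $U$ is the underlying
manifold and $\PP$ parametrizes the pencil. In Section \ref{local} we show that, on densities, the differential has a local
normal form which does not involve the curvature. Where the metric of the pencil is non-degenerate it is a de Rham differential.
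Where the metric degenerates it also contains the differential of the Lie algebra of vector fields on the line, and the
central invariants are the coefficients of the Virasoro cocycle. Theorem \ref{main} is deduced in Section \ref{global}.
The results of \cite{lz1,dlz,cps} are not used, so their holomorphic versions receive a new proof. Hierarchies and
examples are treated in Section \ref{revisited}.

Several ingredients are borrowed. Odd non-local variables were used in \cite{lz2,lv}. Complexes depending polynomially
on the parameter of the pencil, and the passage from densities to functionals, come from \cite{lz3}. The flat ambient
coordinates of a non-local bracket appear in \cite{fer,mn}, and the reflection attached to a degeneration of a flat
pencil in \cite{D}. The computation for vector fields on the line is that of Gelfand and Fuks \cite{fuks}; compare
\cite{bdk}.

We first fix the definitions. All functions on $U$ are holomorphic and all series in $\e$ are formal. Repeated
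Greek indices are summed.

\subsection{Compatible metrics and non-local operators}

Let $U=\Delta_1\times\cdots\times\Delta_n$ be a product of pairwise disjoint open discs in $\mathbb C$, with coordinates
$u^1,\dots,u^n$. As in \cite{ds2}, $g^*$ denotes the inverse of a metric $g$ and $g(Y)$ the $1$-form dual to a vector
$Y$. Consider
\begin{equation}\label{metric}
g_\lambda^*=g^*-\lambda\tilde g^*=\sum_{i=1}^n (u^i-\lambda)f^i(u)\,\p_i\otimes\p_i ,
\end{equation}
where the $f^i$ vanish nowhere. A compatible pair of metrics for which $g^*\tilde g$ has simple non-constant
eigenvalues takes this form near a generic point \cite{mok1}. Let $\nabla^\lambda$ and $R^\lambda$ be the
Levi-Civita connection and the curvature of $g_\lambda$.

\begin{defn}\label{pencil}
A semisimple Ferapontov pencil consists of metrics (\ref{metric}), diagonal endomorphisms $w_1,\dots,w_N$ of $TU$
and a pencil $S_\lambda=S-\lambda\tilde S$ of constant symmetric $N\times N$ matrices, such that the Codazzi and Gauss
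equations
\begin{gather}
(\nabla^\lambda_Yw_\alpha)Z=(\nabla^\lambda_Zw_\alpha)Y,\label{codazzi}\\
R^\lambda_{Y,Z}V=S_\lambda^{\alpha\beta}\big(g_\lambda(w_\beta Z,V)\,w_\alpha Y-g_\lambda(w_\beta Y,V)\,w_\alpha Z\big)
\label{gauss}
\end{gather}
hold wherever $g_\lambda^*$ is non-degenerate.
\end{defn}

The $w_\alpha$ are diagonal exactly when they are self-adjoint for both metrics. They need not be linearly independent,
and $S_\lambda$ need not be invertible. Flat pencils are the case $N=0$. For the integrability of these
equations see \cite{mok2}. With $\p=d/dx$, the Ferapontov operator of $g_\lambda$ sends a covector $\theta$ along a
curve $u(x)$ to
\begin{equation}\label{P0}
P^0_\lambda\theta=g_\lambda^*\nabla^\lambda_x\theta+S_\lambda^{\alpha\beta}\,w_\alpha u_x\;\p^{-1}\theta(w_\beta u_x).
\end{equation}
The contravariant Christoffel symbols of (\ref{metric}) are affine in $\lambda$, and hence so is $P^0_\lambda$.

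\subsection{Deformations and central invariants}

We give degree $s$ to $u^{i,s}=\p^su^i$ and to $\p^s$.

\begin{defn}\label{deform}
A deformation of a semisimple Ferapontov pencil is a pair of series $Q_\lambda=\sum_{k\geq0}\e^kQ_{k,\lambda}$ and
$X_\alpha=\sum_{k\geq0}\e^kX_{k,\alpha}$ with the following properties.
\begin{enumerate}
\item $Q_{k,\lambda}$ is a skew-adjoint matrix differential operator, affine in $\lambda$, and $X_{k,\alpha}$ is a vector of
differential polynomials. Both are homogeneous of degree $k+1$.
\item $Q_{0,\lambda}=g^*_\lambda\nabla^\lambda_x$ and $X_{0,\alpha}=w_\alpha u_x$.
\item For every $\lambda$ the operator
$$
P_\lambda=P-\lambda\tilde P=Q_\lambda+S_\lambda^{\alpha\beta}X_\alpha\,\p^{-1}X_\beta^{T}
$$
satisfies the Jacobi identity.
\item The flows $u_t=X_\alpha$ commute and preserve every $P_\lambda$.
\end{enumerate}
\end{defn}

Condition (4) follows from the others if the $w_\alpha$ are linearly independent and $\det S_\lambda\not\equiv0$
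(Lemma \ref{auto}). In the remaining cases it is an assumption.

A Miura transformation is a substitution $u\mapsto u+\sum_{k\geq1}\e^kZ_k$, with $Z_k$ of degree $k$. If $\ell$ is its
linearization, it replaces $P_\lambda$ by $\ell P_\lambda\ell^*$ and $X_\alpha$ by $\ell(X_\alpha)$. It takes deformations to
deformations with the same $S_\lambda$.

Let $A_{k,\lambda}(u)$ be the coefficient of $\p^{k+1}$ in $Q_{k,\lambda}$, and put
$\sigma_\lambda(\kappa)=\sum_kA_{k,\lambda}\kappa^k$. A Miura transformation replaces $\sigma_\lambda(\kappa)$ by
$T(\kappa)\sigma_\lambda(\kappa)T(-\kappa)^T$, with $T=1+O(\kappa)$ independent of $\lambda$. The non-local terms do not
contribute to this formula, because the $X_\alpha$ vanish on constant curves. The roots
$\lambda^i=u^i+\lambda^i_1\kappa+\lambda^i_2\kappa^2+\cdots$ of $\det\sigma_\lambda(\kappa)$ are therefore invariant.
Following \cite{dlz}, the central invariants are $c_i=\lambda^i_2/(3f^i)$. If there are no terms of order $\e$, then
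\begin{equation}\label{central}
c_i=\frac{A^{ii}_{2,\lambda}(u)}{3(f^i)^2}\Big|_{\lambda=u^i}.
\end{equation}

\section{Deformations of a curved pencil}\label{statement}

\begin{thm}\label{main}
For every semisimple Ferapontov pencil on $U$ the following statements hold.
\begin{enumerate}
\item The central invariant $c_i$ of any deformation depends on $u^i$ only.
\item Any holomorphic functions $c_i$ on $\Delta_i$, $1\leq i\leq n$, are the central invariants of a deformation defined on $U$.
It can be chosen to contain only even powers of $\e$.
\item Two deformations are related by a Miura transformation in a neighbourhood of any given point of $U$ if and only if
they have the same central invariants.
\end{enumerate}
\end{thm}

The proof occupies Sections \ref{statement}--\ref{global}. We start by writing conditions (3) and (4) of Definition
\ref{deform} as one equation.

Let $\hat A$ be the algebra of polynomials over $\cO(U)$ in the $u^{i,s}$, $s\geq1$, and in odd variables
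$\theta_i^s=\p^s\theta_i$, $s\geq0$, of degree $s$. Fix $u_0\in U$. A field is a smooth curve $u:\mathbb R\to U$ with a
smooth covector $\theta$ along it, taking odd values in an auxiliary Grassmann algebra, such that $u-u_0$ and $\theta$
have compact support. On any field, an element of $\hat A$ of positive degree has compact support. As in \cite{mn}, put
$$
\p^{-1}f(x)=\frac12\int\mathrm{sgn}(x-y)f(y)\,dy .
$$
We use functionals $\int f$, where $f$ is a sum of products $a\,(\p^{-1}f_1)\cdots(\p^{-1}f_r)$, with $r\geq0$, $a\in\hat A$ of
positive degree, and the $f_j$ recursively of the same form. Since $\p^{-1}$ is skew-adjoint, the variational derivatives
of $\int f$ are again of this form. These functionals are thus closed under the Schouten bracket
$$
[F,G]=\int\sum_i\Big(\frac{\delta F}{\delta\theta_i}\frac{\delta G}{\delta u^i}
+(-1)^{|F|}\frac{\delta F}{\delta u^i}\frac{\delta G}{\delta\theta_i}\Big).
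$$
This is the canonical odd Poisson bracket on the space of fields, so it satisfies the graded Jacobi identity.

Let $Q_\lambda$ and $X_\alpha$ satisfy conditions (1) and (2) of Definition \ref{deform}. Introduce odd constants
$\tau^1,\dots,\tau^N$ and set
\begin{gather}
\chi_\alpha=\theta(X_\alpha),\qquad \zeta^\alpha=\tau^\alpha+S_\lambda^{\alpha\beta}\p^{-1}\chi_\beta,\label{zeta}\\
\cP=\int\Big(\frac12\theta(P_\lambda\theta)+\chi_\alpha\tau^\alpha\Big).\nonumber
\end{gather}
The components of order $0$, $1$ and $2$ in $\tau$ of the equation
\begin{equation}\label{master}
[\cP,\cP]=0
\end{equation}
say respectively that $P_\lambda$ is Poisson, that the $X_\alpha$ preserve it, and that they commute. So the deformations
are the solutions of (\ref{master}). We have
\begin{equation}\label{grad}
\frac{\delta\cP}{\delta\theta}=Q_\lambda\theta+X_\alpha\zeta^\alpha,\qquad
\frac{\delta\cP}{\delta u^i}=\frac12\frac{\delta}{\delta u^i}\int\theta(Q_\lambda\theta)
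+\sum_{s\geq0}(-\p)^s\Big(\frac{\p\chi_\alpha}{\p u^{i,s}}\zeta^\alpha\Big),
\end{equation}
and a variation $(\dot Q_\lambda,\dot X_\alpha)$ of the data changes $\cP$, to first order, by
\begin{equation}\label{variation}
\int\Big(\frac12\theta(\dot Q_\lambda\theta)+\theta(\dot X_\alpha)\zeta^\alpha\Big).
\end{equation}
In these formulae $\tau$ and $\p^{-1}$ occur only through $\zeta$.

The next two Lemmas are versions of results of Ferapontov \cite{fer} and Maltsev \cite{mal}.

\begin{lem}\label{order0}
Equation (\ref{master}) holds at $\e=0$.
\end{lem}

\begin{proof}
The equation is polynomial in $\lambda$, so we may take $\lambda$ outside the discs $\Delta_i$. Put
$\xi=\delta\cP/\delta\theta=g_\lambda^*\nabla_x^\lambda\theta+\zeta^\alpha w_\alpha u_x$. Vary $u$ along a vector field $Y$ and move
$\theta$ by parallel transport. By (\ref{codazzi}) the variation of $\cP$ is
$$
\int\Big(\frac12g_\lambda^*(\theta,R^\lambda_{Y,u_x}\theta)+\theta\big(\nabla^\lambda_x(w_\alpha Y)\big)\zeta^\alpha\Big).
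$$
Integrate the second term by parts. By (\ref{gauss}), the term containing $\p\zeta^\alpha$ cancels the curvature term. What
remains is
$$
-\int(\nabla^\lambda_x\theta)(w_\alpha Y)\zeta^\alpha=-\int g_\lambda(\xi,w_\alpha Y)\zeta^\alpha ,
$$
where we used the symmetry of $g_\lambda(w_\beta u_x,w_\alpha Y)$ in $\alpha,\beta$. Up to sign, $\frac12[\cP,\cP]$ is obtained
by substituting $Y=\xi$. The parallel transport does not contribute, since $\xi$ is odd and the connection has no torsion.
Finally $g_\lambda(\xi,w_\alpha\xi)=0$, since $w_\alpha$ is self-adjoint.
\end{proof}

\begin{lem}\label{auto}
Suppose that the $w_\alpha$ are linearly independent over $\mathbb C$ and that $\det S_\lambda\not\equiv0$. Then condition (4)
of Definition \ref{deform} follows from conditions (1)--(3).
\end{lem}

\begin{proof}
It suffices to prove (\ref{master}) when $S_\lambda$ is invertible. By (\ref{grad}), $[\cP,\cP]=\int F$, where $F$ is a
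polynomial in $\zeta$ whose coefficients involve only terms of degree at least $2$. By hypothesis the integral vanishes
for $\tau=0$. Choose a curve on which the $w_\alpha u_x$ are linearly independent. Given odd constants $\tau^\alpha$, there is
a covector along it with $\frac12S^{\alpha\beta}_\lambda\int\theta(w_\beta u_x)=\tau^\alpha$. Stretch this field in $x$ by a
factor $L$, place it to the left of an arbitrary field, and apply the hypothesis to the union. Let $L\to\infty$ in each order
of $\e$. The integral over the stretched part is $O(1/L)$. On the other part $\zeta$ is shifted by a constant which
tends to $\tau$. Hence $\int F=0$ for every $\tau$.
\end{proof}

\section{The deformation complex}\label{complex}

We now regard the $\zeta^\alpha$ as independent odd variables of degree $0$, and extend $\p$ to $\hat A[\zeta,\lambda][[\e]]$ by
\begin{equation}\label{dzeta}
\p\zeta^\alpha=S^{\alpha\beta}_\lambda\chi_\beta,\qquad\p\lambda=0 .
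\end{equation}
Elements of this algebra are evaluated on fields by means of (\ref{zeta}). The evaluation is injective, as one sees from
the terms of highest order in $\tau$. At $\e=0$ the derivation $\p$ is injective in positive degree. Indeed, if $s\geq1$ is the
highest order of a derivative occurring in $f$, then $\p f$ depends on a derivative of order $s+1$.

The excess of a monomial is its degree in $\lambda$ minus the number of its factors $\theta_i^s$. Let
$C\subset\hat A[\zeta,\lambda]$ be spanned by the monomials of excess at most $-1$. Let $C^p_d$ be its part of degree $d$ with
$p$ odd factors, counting both the $\theta_i^s$ and the $\zeta^\alpha$. The derivation $\p$ does not increase the excess. By
(\ref{grad}), $\delta\cP/\delta\theta_i$ has excess at most $0$ and $\delta\cP/\delta u^i$ has excess at most $-1$.

\begin{lem}\label{inj}
Let $d\geq2$, $1\leq k\leq\infty$ and $f=\sum_j\e^jf_j$ with $f_j\in C^p_{d+j}$. Then $\int f=O(\e^k)$ if and only if
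$f=\p h+O(\e^k)$ for some $h=\sum_j\e^jh_j$ with $h_j\in C^p_{d+j-1}$.
\end{lem}

\begin{proof}
Such an $h$ has compact support on every field, so $\int\p h=0$. Conversely, let $f_j=\sum_If_I\zeta^I$, $j<k$, be the first
non-zero coefficient of $f$. For $I$ of maximal length the coefficient of $\e^j\tau^I$ in $\int f$ is the local functional
$\int f_I$. It vanishes, so $f_I=\p h_I$ by the exactness of the variational complex, and $h_I\in C$. Subtracting
$\e^j\p(h_I\zeta^I)$ from $f$, for all such $I$, lowers the maximal length in $f_j$. Finitely many steps remove $f_j$, and we pass
to the next order.
\end{proof}

\begin{lem}\label{derivation}
Suppose that (\ref{master}) holds. Then $\hat A[\zeta,\lambda][[\e]]$ has an odd derivation $\cD$, linear over $\mathbb C[\lambda]$ and
not increasing the excess, such that
$$
\cD u=Q_\lambda\theta+X_\alpha\zeta^\alpha,\qquad\cD\p=\p\cD,\qquad\cD^2=0,\qquad\Big[\cP,\int f\Big]=\int\cD f
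$$
for all $f$ of positive degree.
\end{lem}

\begin{proof}
The Hamiltonian vector field of $\cP$ on the space of fields commutes with $\p$ and has square zero. It maps $u$ and $\theta$
to the expressions (\ref{grad}). It remains to see that it maps $\zeta^\alpha$ to an element of our algebra of excess at most
$0$. The image of $\chi_\beta$ has coefficients in $C^2_{2+j}$, and its integral $[\cP,\int\chi_\beta]$ vanishes by condition (4).
By Lemma \ref{inj} this image equals $\p m_\beta$, where $m_\beta$ has coefficients in $C^2_{1+j}$. As $m_\beta$ has compact
support, $\p^{-1}\p m_\beta=m_\beta$. Thus $\zeta^\alpha$ is mapped to $S^{\alpha\beta}_\lambda m_\beta$.
\end{proof}

From here to the end of Section \ref{global}, $\p$, $\cD$ and $\int$ are taken at $\e=0$ unless they are applied to a series in $\e$. This is
allowed by Lemma \ref{order0}. For $k\geq1$ we obtain a complex $(K_k,\cD)$, where
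$$
K^p_k=C^p_{p+k-1}\big/\p C^p_{p+k-2}.
$$
The bound on the excess has the following effect. The space $K^0_k$ is zero. The classes in $K^1_k$ are represented by $\theta(Z)$,
with $Z$ of degree $k$ and independent of $\lambda$. After integration by parts, the classes in $K^2_k$ are represented by the
integrands (\ref{variation}), with $\dot Q_\lambda$ affine in $\lambda$, $\dot X_\alpha$ independent of $\lambda$, and both of degree $k+1$.

\begin{prop}\label{obstruction}
Let $k\geq1$.
\begin{enumerate}
\item Suppose that (\ref{master}) holds modulo $\e^k$ and that $H^3(K_k)=0$. Then the terms of order $\e^k$ in $Q_\lambda$ and
$X_\alpha$ can be chosen so that it holds modulo $\e^{k+1}$.
\item A change of the terms of order $\e^k$ preserves the validity of (\ref{master}) modulo $\e^{k+1}$ if and only if its class in
$K^2_k$ is a cocycle.
\item If this cocycle is a coboundary, the change is produced, modulo $\e^{k+1}$, by a Miura transformation $u\mapsto u+\e^kZ$.
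\end{enumerate}
\end{prop}

\begin{proof}
By (\ref{variation}), a change with class $f$ adds $\e^k\int f$ to $\cP$ and $\e^k\int\cD f$ to $\frac12[\cP,\cP]$, modulo $\e^{k+1}$.
Together with Lemma \ref{inj} this proves (2).

By (\ref{grad}), $\frac12[\cP,\cP]$ is the integral of a series with coefficients in $C^3_{2+j}$. In the situation of (1), Lemma
\ref{inj} shows that it equals $\e^k\int F+O(\e^{k+1})$ with $F\in C^3_{k+2}$. The identity $[\cP,[\cP,\cP]]=0$ gives $\int\cD F=0$,
so $F$ is a cocycle in $K^3_k$. We make the change $f$ with $\cD f=-F$ in $K^3_k$.

Finally, $u\mapsto u+\e^kZ$ changes $\cP$ by $\e^k$ times its Lie derivative along $Z$, up to sign and higher orders. This is
$\pm\e^k\int\cD(\theta(Z))$. Since $\cP$ determines $X_\alpha$ and $Q_\lambda$, statement (3) follows.
\end{proof}

\section{The local geometry of the complex}\label{local}

Let $\cA$ be the sheaf on $U\times\PP$ of polynomials in $u^{i,s}$ ($s\geq1$), $\theta^s_i$ and $\zeta^\alpha$ with the following coefficients.
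The coefficient of a monomial with $m$ factors $\theta_i^s$ is holomorphic in $(u,\lambda)$, except for a pole of order at most $m$
along $\lambda=\infty$. Let $\cC=\cA\otimes\cO(-1)$ be defined in the same way with $m-1$ in place of $m$. Its space of global sections
in bidegree $(p,d)$ is $C^p_d$. Since $\p$ and $\cD$ do not increase the excess, they act on $\cA$ and on $\cC$. They are linear over
functions of $\lambda$, so $\cA$ and $\cC$ are locally isomorphic, together with these operators. Put
$$
\cF=\cC/\p\cC,\qquad\Sigma_i=\{\lambda=u^i\}\subset U\times\PP .
$$
The hypersurfaces $\Sigma_i$ are disjoint, and $g_\lambda^*$ degenerates exactly on their union. We sometimes write a prime for $\p$.

\begin{prop}\label{normal}
Let $q\in U\times\PP$. There are functions $z^1,\dots,z^n$ of $(u,\lambda)$, vanishing at $q$ and forming coordinates on $U$ for each nearby
$\lambda$, with the following properties. Write $z^{j,s}=\p^sz^j$, and let $\cO_q$ be the ring of holomorphic germs at $q$.
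\begin{enumerate}
\item If $q$ lies on no $\Sigma_i$, then $\cA_q$ is freely generated over $\cO_q$ by the $z^{j,s}$ with $s\geq1$, the $\cD z^{j,s}$ with $s\geq0$,
and odd elements $\vartheta^1,\dots,\vartheta^{n+N}$ of degree $0$ with $\cD\vartheta^a=0$.
\item If $q\in\Sigma_i$, then $\cA_q$ is freely generated over $\cO_q$ by the $z^{j,s}$ with $s\geq1$, the $\cD z^{j,s}$ with $j\neq i$ and $s\geq0$,
odd elements $\vartheta^a$, $a\neq i$, of degree $0$ with $\cD\vartheta^a=0$, and the derivatives $\p^s\eta$, $s\geq0$, of one more odd
element $\eta$ of degree $0$. With $z=z^i$,
\begin{equation}\label{vir}
\cD z=2z\eta'+z'\eta,\qquad\cD\eta=\eta\eta'.
\end{equation}
On $\Sigma_i$ the coefficient of $\theta_i$ in $\eta$ is $f^i/2$.
\end{enumerate}
In both cases the odd generators of degree $0$ are linear in $(\theta,\zeta)$.
\end{prop}

\begin{proof}
(1) If $q$ lies over $\lambda=\infty$, replace $\theta$, $g_\lambda^*$ and $S_\lambda$ by $\lambda\theta$, $g^*_\lambda/\lambda$ and $S_\lambda/\lambda$.
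This preserves (\ref{codazzi}), (\ref{gauss}), (\ref{dzeta}) and the formula for $\cD u$. In all cases the metric is then holomorphic and
non-degenerate near $q$. On the bundle $T^*U\oplus\mathbb C^N$ consider the Gauss--Weingarten connection
$$
\hat\nabla_Y(\theta,\zeta)=\Big(\nabla^\lambda_Y\theta+\zeta^\alpha g_\lambda(w_\alpha Y),\;
Y(\zeta^\alpha)-S_\lambda^{\alpha\beta}\theta(w_\beta Y)\Big).
$$
It is flat by (\ref{codazzi}) and (\ref{gauss}), because the $w_\alpha$ are self-adjoint and commute. The bundle-valued $1$-form
$Y\mapsto(g_\lambda(Y),0)$ is $\hat\nabla$-closed, because $\nabla^\lambda$ has no torsion and the $w_\alpha$ are self-adjoint.

Take the parallel frame which agrees with the coordinate frame at the point of $U$ under $q$. It is holomorphic in $\lambda$. In this frame
the closed form has components $dy^a$, $1\leq a\leq n+N$, where we let the $y^a$ vanish at that point. Let $\vartheta^a$ be the
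components of $(\theta,\zeta)$. Equation (\ref{dzeta}) and the formula for $\cD u$ say that
$\hat\nabla_x(\theta,\zeta)=(g_\lambda(\cD u),0)$. In other words
\begin{equation}\label{ambient}
\p\vartheta^a=\cD y^a,\qquad\text{and hence}\qquad\cD\vartheta^a=0 .
\end{equation}
The second equation follows from $\p\cD\vartheta^a=\cD^2y^a=0$ and the injectivity of $\p$.

The functions $z^j=y^j$, $j\leq n$, are coordinates. The $\vartheta^a$ are related to $(\theta,\zeta)$ by a matrix which is the identity at $q$.
For $j\leq n$ the elements $\cD z^{j,s}=\p^{s+1}\vartheta^j$ are obtained from the $\theta^{s+1}_l$ by the upper left $n\times n$ block of this matrix, up to
terms linear in $\zeta$ and in lower derivatives of $\theta$. The change of generators is therefore triangular and invertible.

(2) Put $u^i=\lambda+t^2$. In the coordinates $t$ and $u^j$, $j\neq i$,
$$
g_\lambda=\frac{4\,dt^2}{f^i}+\sum_{j\neq i}\frac{(du^j)^2}{(u^j-\lambda)f^j}.
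$$
This metric is holomorphic and non-degenerate at $t=0$. The $w_\alpha$ are holomorphic there too, because they are diagonal. All these tensors
are invariant under the reflection $t\mapsto-t$. We repeat the construction of (1) on this double cover, normalizing the frame and
the $y^a$ at the point where $t=0$ and the $u^j$, $j\neq i$, take their values at $q$. The index $i$ now refers to $t$.

The reflection changes the sign of the $i$-th vector of the frame and fixes the others. The $dt$-component of $\theta$ is $2t\theta_i$. When
expressed through $\theta_1,\dots,\theta_n$ and $\zeta$, the elements $y^i$ and $\vartheta^i$ are therefore odd functions of $t$, and the
other $y^a$ and $\vartheta^a$ are even. Moreover $y^i/t$ does not vanish at $q$. Hence
$$
z=(y^i)^2,\qquad\eta=\vartheta^i/y^i,\qquad z^j=y^j\ \ (j\neq i,\ j\leq n),\qquad\vartheta^a\ \ (a\neq i)
$$
belong to $\cA_q$. The function $z$ is $u^i-\lambda$ times a unit, and the $z^j$, $j\neq i$, restrict to coordinates on $\{u^i=\lambda\}$ for fixed $\lambda$.
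So we have a coordinate system. At $q$ the $\vartheta^a$, $a\neq i$, reduce to the $\theta_j$, $j\neq i$, and the $\zeta^\alpha$, while the coefficient
of $\theta_i$ in $\eta$ is non-zero. The triangular argument of (1) now gives the stated generators.

Equations (\ref{ambient}) hold for $t\neq0$. They give
$$
\cD z=2y^i(y^i\eta)'=2z\eta'+z'\eta,\qquad0=\cD(y^i\eta)=y^i(\eta'\eta+\cD\eta).
$$
By continuity, (\ref{vir}) and the equations (\ref{ambient}) with $a\neq i$ hold near $q$. Comparing the coefficients of $\theta_i'$ in the first
equation of (\ref{vir}) we find $(u^i-\lambda)f^i\,\p_iz=2z\,\p\eta/\p\theta_i$. The last statement follows on letting $\lambda\to u^i$.
\end{proof}

In these generators the curvature is visible only in the action of $\p$ on the $\vartheta^a$. It does not affect the
cohomology of $\cD$.

\begin{cor}\label{densities}
Let $\cO_\lambda\subset\cO_q$ be the ring of germs depending only on $\lambda$. The cohomology of $(\cA_q,\cD)$ is
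$\cO_\lambda\otimes\Lambda[\vartheta^a]$ if $q$ lies on no $\Sigma_i$. If $q\in\Sigma_i$ it is
$$
\cO_\lambda\otimes\Lambda[\vartheta^a:a\neq i]\otimes\langle1,\ \eta\eta'\eta''\rangle .
$$
\end{cor}

\begin{proof}
Let $\iota$ be the odd derivation which sends each generator $\cD z^{j,s}$ to $z^{j,s}$ and kills $\cO_q$ and the other generators. Then
$\cD\iota+\iota\cD$ is the Euler operator in the variables $z^{j,s}$ and $\cD z^{j,s}$, $s\geq0$, where $j\neq i$ if $q\in\Sigma_i$. It is invertible on
the ideal which they generate. This ideal is thus acyclic, which proves the first statement.

For the second we are left with the variables $\lambda$, $\vartheta^a$, $\p^sz$ and $\p^s\eta$. By (\ref{vir}), the anticommutator of $\cD$ with
$\p/\p\eta'$ is the derivation which multiplies $\p^sz$ by $s+2$ and $\p^s\eta$ by $s-1$, and kills $\lambda$ and the $\vartheta^a$. Its
eigenvalues are integers, so dividing by the non-zero ones preserves convergence in $z$. The cohomology is therefore that of its kernel.
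The kernel is free over $\cO_\lambda\otimes\Lambda[\vartheta^a]$ with basis $1,\eta',\eta\eta'',\eta\eta'\eta''$. The only non-zero differential of a
basis element is $\cD\eta'=\eta\eta''$.
\end{proof}

Let $\cH^p_d$ be the cohomology sheaf of $(\cF,\cD)$ in bidegree $(p,d)$. To describe $\cH^2_3$ we use the ideal $J$ generated by the
$\zeta^\alpha$ and the $u^{j,s}$, $s\geq1$. It is stable under $\p$. Modulo $J$ and the image of $\p$, a section $f$ of $\cC^2_3$ has a unique
expression $\frac12\sum A^{jl}(u,\lambda)\theta_j\theta_l'''$ with $A$ symmetric. In agreement with (\ref{central}), put
$$
c_i(f)=\frac{A^{ii}}{3(f^i)^2}\Big|_{\Sigma_i}.
$$

\begin{prop}\label{sheaves}
Let $d\geq1$. Then $\cH^p_d=0$ unless $d=3$ and $p\geq2$. The sheaf $\cH^2_3$ is supported on the union of the $\Sigma_i$. On $\Sigma_i$ the map
$f\mapsto c_i(f)$ identifies it with the sheaf of holomorphic functions depending only on $u^i$.
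\end{prop}

\begin{proof}
We may work in $\cA_q$. Let $f$ have bidegree $(p,d)$ and let $\cD f=\p b$. Then $b$ has bidegree $(p+1,d)$, and $\cD b=0$ by the injectivity
of $\p$. By Corollary \ref{densities}, the only cohomology of $\cA_q$ in positive degree occurs for $q\in\Sigma_i$, in degree $3$ and with at least three
odd factors. Suppose that $d\neq3$, or $p\leq1$, or $q$ lies on no $\Sigma_i$. Then $b=\cD h$. The element $f-\p h$ is closed, hence
exact. This proves the vanishing statements.

Now let $q\in\Sigma_i$ and $(p,d)=(2,3)$. Equation (\ref{vir}) gives
$$
\cD(\eta'\eta'')=\eta\eta'\eta'''=\p(\eta\eta'\eta''),
$$
so $\eta'\eta''$ is a cocycle of $\cF$. Write $b=c(\lambda)\eta\eta'\eta''+\cD h$. Then $f-c(\lambda)\eta'\eta''-\p h$ is closed, hence exact. So every class
has the form $c(\lambda)\eta'\eta''$.

The map $c_i$ vanishes on coboundaries. Indeed, a section of $\cF^1_2$ is represented by $\theta(Z)+\rho_\alpha\zeta^\alpha$, where $Z$ and $\rho_\alpha$ are
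differential polynomials in $u$ of degree $2$. Modulo $J$ its differential is
$$
-\sum_{j,l}\frac{\p Z^j}{\p u^{l,2}}\,(u^l-\lambda)f^l\,\theta_j\theta_l''' ,
$$
and the coefficient with $j=l=i$ vanishes on $\Sigma_i$. On the other hand $\eta'\eta''\equiv-\eta\eta'''$ modulo the image of $\p$. By the last statement
of Proposition \ref{normal}(2), the value of $c_i$ on $c(\lambda)\eta'\eta''$ is $-c(u^i)/6$. Hence $c_i$ is an isomorphism.
\end{proof}

\section{The classification of deformations}\label{global}

\begin{prop}\label{cohomology}
\begin{enumerate}
\item For $k\geq3$ the complex $K_k$ is acyclic.
\item $H^1(K_2)=0$, and $(c_1,\dots,c_n)$ is an isomorphism from $H^2(K_2)$ onto $\bigoplus_i\cO(\Delta_i)$.
\item Every cocycle in $K^2_1$ becomes a coboundary on a smaller polydisc around any given point of $U$.
\end{enumerate}
\end{prop}

\begin{proof}
Each $\cC^p_d$ is a finite sum of line bundles $\cO(m-1)$ with $m\geq0$. Since $U$ is a polydisc, it has no higher cohomology on $U\times\PP$.

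For $d\geq2$ the sequence
$$
0\to\cC^p_{d-1}\stackrel{\p}{\to}\cC^p_d\to\cF^p_d\to0
$$
is exact. So $\cF^p_d$ has no higher cohomology, and its space of global sections is $C^p_d/\p C^p_{d-1}$. The same holds for $\cF^0_1$. To see this, note that the
kernel of $\p$ on $\cC^0_0$ is the topological inverse image of $\cO_{\PP}(-1)$. It has no cohomology, because $U$ is contractible. Neither have
$\cC^0_0$ and $\cC^0_1$, and hence neither has $\cF^0_1$.

For $k\geq2$ it follows that the cohomology of $K_k$ is the hypercohomology of the complex of sheaves $(\cF^p_{p+k-1})_{p\geq0}$. If $k\geq3$, the
equation $p+k-1=3$ forces $p\leq1$, so this complex is exact by Proposition \ref{sheaves}. If $k=2$, its only cohomology sheaf is $\cH^2_3$. Thus
$H^1(K_2)=0$ and $H^2(K_2)$ is the space of global sections of $\cH^2_3$. This proves (1) and (2).

For (3) we use the following fact: every sheaf $\mathcal M$ of $\cO_{\PP}$-modules, coherent or not, satisfies $H^r(\PP,\mathcal M)=0$ for $r\geq2$.
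For $r\geq3$ this holds because $\PP$ has real dimension two. The functor $H^2$ is therefore right exact. Now $\mathcal M$ is a quotient of a direct sum of
sheaves $\cO_V$, extended by zero from open sets $V$. The group $H^2$ of this sum is $\bigoplus H^2_c(V,\cO)$, which vanishes by the Dolbeault resolution.

Restrict all our sheaves topologically to $\{u_1\}\times\PP$, where $u_1$ is the given point. They become sheaves of $\cO_{\PP}$-modules. Their cohomology is the
direct limit of the cohomology over $U'\times\PP$, for polydiscs $U'\ni u_1$. So the $\cC^p_d$ still have no higher cohomology. By the fact just proved, the same is true
of their quotients by $\cO_{\PP}$-submodules, in particular of $\cF^p_d$ and $\p\cC^p_{d-1}$. Hence the sections of $\cF^p_d$ lift to sections of $\cC^p_d$, and the
sections of the complex $(\cF^p_p)_{p\geq0}$ compute its hypercohomology. By Proposition \ref{sheaves}, $\cH^1_1=\cH^2_2=0$. The second hypercohomology group is
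therefore $H^2(\PP,\cH^0_0)$, which is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use Propositions \ref{obstruction} and \ref{cohomology} throughout.

The terms of order $\e$ of a deformation form a cocycle in $K^2_1$. On a smaller polydisc around the given point they are removed by a Miura transformation.
The terms of order $\e^2$ then form a cocycle $f\in K^2_2$. By (\ref{central}) the central invariants are the $c_i(f)$. Thus $c_i$ depends only on $u^i$ on the
smaller polydisc, and hence on $U$. This proves (1).

Given the functions $c_i$, choose a cocycle in $K_2^2$ with these invariants and take it as the term of order $\e^2$. Then (\ref{master}) holds modulo $\e^3$. Since
$H^3(K_k)=0$ for $k\geq3$, the solution extends to all orders on $U$. At an odd order no correction is needed, since $[\cP,\cP]$ is even in $\e$ whenever $\cP$ is.
This proves (2).

Central invariants are preserved by Miura transformations. Conversely, take two deformations with the same central invariants and remove their terms of order $\e$ on a
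common polydisc. Their terms of order $\e^2$ differ by a coboundary, so they can be made equal. If the deformations agree modulo $\e^k$, $k\geq3$, then $H^2(K_k)=0$
provides a transformation $u\mapsto u+\e^kZ$, on the same polydisc, after which they agree modulo $\e^{k+1}$. The composition of these transformations is a
well-defined series in $\e$. This proves (3).
\end{proof}

\section{The hierarchies of curved pencils revisited}\label{revisited}

For a diagonal endomorphism $w=\mathrm{diag}(w^1,\dots,w^n)$ the Codazzi equation (\ref{codazzi}) does not depend on $\lambda$. It reads
\begin{equation}\label{tsarev}
\p_jw^i=\frac{\p_jf^i}{2f^i}\,(w^i-w^j),\qquad i\neq j .
\end{equation}
By (\ref{gauss}) the components of the curvature with three distinct indices vanish. This is the compatibility condition of (\ref{tsarev}), whose solutions therefore
depend on $n$ functions of one variable \cite{tsarev}. The flows $u_t=wu_x$ form the hydrodynamic hierarchy of the pencil.

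\begin{thm}\label{hierarchy}
Consider a deformation of a semisimple Ferapontov pencil. The following statements hold near any point of $U$.
\begin{enumerate}
\item For every solution $w$ of (\ref{tsarev}) there is a unique flow
$$
u_t=Y_w=wu_x+\sum_{k\geq1}\e^kY_k ,
$$
with $Y_k$ a vector of differential polynomials of degree $k+1$, which preserves every $P_\lambda$ and commutes with every $X_\alpha$.
\item The flows $Y_w$ commute and depend linearly on $w$, and $X_\alpha=Y_{w_\alpha}$.
\item Each $Y_w$ is Hamiltonian, with a local Hamiltonian, with respect to $\tilde P$ and to every $P_\lambda$ with $\lambda$ outside the discs $\Delta_i$.
Here $\p^{-1}$ is applied to total derivatives and denotes a suitable local primitive.
\end{enumerate}
\end{thm}

\begin{proof}
Adjoin $w$ to the $w_\alpha$ and border $S_\lambda$ by zeros. This gives another semisimple Ferapontov pencil. By Theorem \ref{main} it has a deformation with the given
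central invariants. Forgetting its last flow, we obtain a deformation of the original pencil, which is Miura equivalent to the given one. The image of the last flow under
this equivalence is $Y_w$.

Suppose that $[\cP,\int\theta(Y)]=0$ and that the first non-zero term of $Y$ has degree $k\geq2$. This term is a cocycle in $K^1_k$. But $H^1(K_k)=0$ and $K^0_k=0$, so
it vanishes, a contradiction. Applied to the difference of two flows with the same leading term, this gives uniqueness. Linearity and the equality
$X_\alpha=Y_{w_\alpha}$ follow. Applied to the commutator of two of the flows, all of whose terms have degree at least $2$, it gives commutativity.

For (3), fix $\lambda\in\PP$ outside the discs. The operator $\tilde P$ corresponds to $\lambda=\infty$, with the rescaling used in Proposition \ref{normal}. Let $\p$ and $\cD$ now be the
operators of the deformed structure. By Lemmas \ref{inj} and \ref{derivation}, $\theta(Y_w)$ is $\cD$-closed modulo the image of $\p$. The proofs of Corollary \ref{densities} and Proposition
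\ref{sheaves} apply for this fixed $\lambda$ on a ball in the coordinates $z^j$. They show that at $\e=0$ there is no cohomology of positive degree modulo $\p$. By induction on the order in $\e$,
there is a series $H$ of differential polynomials in $u$ such that $\theta(Y_w)+\cD H$ lies in the image of $\p$. Put $\varphi=\delta H/\delta u$. Integrating by parts,
$$
\theta(Y_w)+\varphi(Q_\lambda\theta+X_\alpha\zeta^\alpha)=\p(h+r_\alpha\zeta^\alpha),
$$
where $h$ is linear in the $\theta_i^s$ and the $r_\alpha$ are series of differential polynomials in $u$. The coefficient of $\zeta^\alpha$ gives $\p r_\alpha=\varphi(X_\alpha)$. The remaining terms give
$$
Y_w=Q_\lambda\varphi+S_\lambda^{\alpha\beta}X_\alpha r_\beta=P_\lambda\frac{\delta H}{\delta u}.
$$
\end{proof}

\textbf{Remark:} By Theorem \ref{hierarchy}(2), the $X_\alpha$ satisfy every linear relation with constant coefficients which holds among the $w_\alpha$. Dispersion therefore creates no
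new non-local terms. In particular, if $P^0_\lambda$ is local, so is every deformation in the sense of Definition \ref{deform}.

\medskip

\noindent{\bf Example (the modified Saito construction):} The pencil $(h,\tilde h)$ of \cite{ds2} on the orbit space of a Coxeter group is compatible and generically semisimple. The metric
$h$ has constant curvature $s$ and $\tilde h$ is flat. Near a generic point it is a Ferapontov pencil with $N=1$, $w_1=\mathrm{Id}$ and $S_\lambda=s$. Its deformations are
classified by $n$ arbitrary functions of one variable, and each carries a hierarchy of commuting local flows. In all of them $\tilde P$ is local and the non-local part of $P$ is
exactly $s\,u_x\p^{-1}u_x^T$.

\medskip

\noindent{\bf Example (natural submanifolds):} Take a flat pencil (\ref{metric}) in $n+N$ variables, for instance that of a semisimple Frobenius manifold, and fix $u^{n+\alpha}=\mu_\alpha$ for
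$1\leq\alpha\leq N$; compare \cite{str}. The unit vectors along the $\p_{n+\alpha}$ form a parallel normal frame. The Gauss and Codazzi equations of this submanifold are
(\ref{gauss}) and (\ref{codazzi}) with
$$
w_\alpha^i=\sqrt{f^{n+\alpha}}\;\frac{\p_{n+\alpha}f^i}{2f^i},\qquad S_\lambda=\mathrm{diag}(\mu_1-\lambda,\dots,\mu_N-\lambda).
$$
Theorems \ref{main} and \ref{hierarchy} thus apply to these submanifolds in every codimension.

\medskip

\noindent{\bf Example (pencils which are not conformally flat):} Let $F$ be a polynomial without zeros in the discs $\Delta_i$, and let
$$
f^i=\frac{F(u^i)}{\prod_{l\neq i}(u^i-u^l)} .
$$
These metrics belong to the dispersionless coupled KdV systems \cite{fp}. The curvature of $g_\lambda$ is diagonal. The sectional curvature $K_{ij}$ of a coordinate plane is $-\frac14$ times the divided
difference of $(v-\lambda)F(v)$ at the points $u^1,\dots,u^n,u^i,u^j$. The coefficients of
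$$
\sum_{a\geq0}w^i_a\,y^a=(1-yu^i)^{-1}\prod_{l=1}^n(1-yu^l)^{-1/2}
$$
solve (\ref{tsarev}), and $\sum_{a+b=m}w^i_aw^j_b$ is the divided difference of $v^{n+1+m}$ at the same points. So (\ref{gauss}) holds if $S_\lambda^{ab}$ is $-\frac14$ times the coefficient of
$v^{n+1+a+b}$ in $(v-\lambda)F(v)$. The number of non-local terms grows with the degree of $F$. For $n\geq4$ and $F=v^{n+2}$,
$$
K_{12}+K_{34}-K_{13}-K_{24}=-\tfrac14(u^1-u^4)(u^2-u^3)\neq0 ,
$$
so the Weyl tensor of $g_\lambda$ does not vanish. No reciprocal change of $x$ makes this pencil local. By Theorem \ref{main} it has, locally and up to Miura transformations, exactly one
deformation for each choice of central invariants.

\end{document}
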